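\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,url}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{subsec}[theorem]{}
\theoremstyle{remark}
\newtheorem*{notation*}{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fsl}{\mathfrak{sl}}
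\newcommand{\fso}{\mathfrak{so}}
\newcommand{\fsu}{\mathfrak{su}}
\newcommand{\fsp}{\mathfrak{sp}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\title[Strongly dense free subgroups]
{Strongly dense free subgroups\\ of Zariski dense groups in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A non-abelian free subgroup of a semisimple algebraic group is strongly dense
if all its non-abelian subgroups are Zariski dense.
Breuillard, Green, Guralnick and Tao asked whether every Zariski dense subgroup contains one.
We prove this for the Zariski dense subgroups of every noncompact real simple group, split or not,
other than ${\rm SO}(p,q)$, ${\rm SU}(p,q)$, ${\rm Sp}(p,q)$ with $q>2p$ and four further groups.
We deduce that, over any field of characteristic~0, it holds for every Zariski dense subgroup
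of an absolutely simple group whose trace field is not a totally real algebraic extension of $\Q$.
\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}

\section{Introduction}

Throughout, semisimple groups are connected and nontrivial,
and a subgroup is called \emph{dense} if it is Zariski dense.

Let $G$ be a semisimple group over a field $K$ of characteristic 0.
A non-abelian free subgroup of $G(K)$ is \emph{strongly dense}
if each of its non-abelian subgroups is dense in $G$.
By Tits \cite{Tits}, every dense subgroup $\Gamma\subset G(K)$ contains a dense free subgroup.
Breuillard, Green, Guralnick and Tao \cite{BGGT} asked whether $\Gamma$
always contains a \emph{strongly} dense free subgroup.

Call a simple real Lie algebra \emph{admissible} if it is noncompact and is not isomorphic to any of
\begin{gather*}
\fso(p,q),\quad \fsu(p,q),\quad \fsp(p,q)\qquad (q>2p),\\
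\fsp(1,2),\quad \fsl_3(\HH),\quad \fe_{6(-26)},\quad \ff_{4(-20)}.
\end{gather*}
Every complex simple Lie algebra other than $\fsl_2(\C)\simeq\fso(1,3)$ is admissible as a real Lie algebra.
So is every noncompact real form of $G_2$, $E_7$ or $E_8$.

We prove two theorems, one over $\R$ and one over an arbitrary field.

\begin{theorem}\label{t:real}
Let $G$ be a semisimple $\R$-group such that all simple ideals of $\Lie G(\R)$ are admissible.
Then every dense subgroup $\Gamma\subset G(\R)$ contains a pair of elements
that freely generate a strongly dense subgroup.
The pair can be chosen so that all nearby pairs in $G(\R)\times G(\R)$ have the same property.
\end{theorem}

By Borel's density theorem, this applies to lattices.

\begin{corollary}
For $G$ as in Theorem \ref{t:real}, every lattice in $G(\R)$ contains a strongly dense free subgroup.
Examples are the lattices in ${\rm SL}_n(\C)$ for $n\ge3$ (regarded as a real group),
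in ${\rm SL}_n(\HH)$ for $n\ge4$, in ${\rm SO}^*(2n)$ for $n\ge5$,
and in ${\rm SU}(p,q)$ for $1\le p\le q\le 2p$.
\end{corollary}

Now let $K$ be algebraically closed of characteristic 0, and let $\Gamma\subset G(K)$ be dense.
Let $G_1,\dots,G_t$ be the simple factors of the adjoint group of $G$,
with projections $\rho_i\colon G\to G_i$.
The \emph{trace field} $k_i\subset K$ is generated by the traces of the operators
$\Ad\rho_i(\gamma)$, $\gamma\in\Gamma$.
By Vinberg \cite{Vinberg}, Theorem 1, there is a $k_i$-form $\mathcal G_i$ of $G_i$
with $\rho_i(\Gamma)\subset\mathcal G_i(k_i)$.

\begin{theorem}\label{t:field}
Assume that no $G_i$ has type $A_1$, and that each $i$ satisfies one of the following conditions:
\begin{enumerate}
\item[(a)] $k_i$ is not a totally real algebraic extension of $\Q$;
\item[(b)] $k_i$ is algebraic over $\Q$, and $\Lie\mathcal G_i(\R)$ is admissible
for some embedding $k_i\hookrightarrow\R$.
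\end{enumerate}
Then $\Gamma$ contains a strongly dense free subgroup.
\end{theorem}

In a simple group of type $A_1$, every non-abelian free subgroup is strongly dense.
Thus, for simple $G$, the question of \cite{BGGT} has an affirmative answer
as soon as one adjoint trace of $\Gamma$ is transcendental or has a non-real conjugate.

Both theorems rest on a statement about triples of flags.
For a semisimple $\R$-group $G$, let $X$ be the manifold of its minimal parabolic $\R$-subgroups.
A loxodromic element $w\in G(\R)$ has an attracting fixed point $w^+$
and a repelling fixed point $w^-$ in $X$; see Section \ref{s:flags}.

\begin{theorem}\label{t:triples}
Let $G$ be as in Theorem \ref{t:real}.
There is a proper Zariski closed subset $D\subset X^3$, stable under $G(\R)$
and under permutations of the factors, for which the following holds.
Let $H\subset G$ be a connected $\R$-subgroup, and let $w\in H(\R)$ be loxodromic in $G$.
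Suppose that each of the orbits $H(\R)w^+$ and $H(\R)w^-$ contains three points forming a triple outside $D$.
Then either $H=G$, or $\Ad w$ has the same eigenvalues on two distinct ideals of $\Lie G(\R)$
isomorphic to $\fsl_2(\R)$.
\end{theorem}

Section \ref{s:reductions} derives Theorems \ref{t:real} and \ref{t:field} from Theorem \ref{t:triples},
whose proof occupies Sections \ref{s:parabolic}--\ref{s:proof}.
It is essential that one closed set $D$ serves for all $H$.
This comes from the finiteness of the number of conjugacy classes of semisimple $\R$-subgroups,
which Borovoi, Daw and Ren \cite{BDR} deduce from Richardson's rigidity theorem \cite{Richardson}.

\begin{subsec}
We do not answer the question of \cite{BGGT} in full.
For simple groups in characteristic 0, we leave open the case
where the trace field is totally real and no real place gives an admissible form,
as for ${\rm SO}(1,n)(\mathbb Z)$ with $n\ge4$.
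Positive characteristic is not treated.
Some restriction on the real form is unavoidable in the last assertion of Theorem \ref{t:real}:
by Proposition \ref{p:fail}, that assertion is false for ${\rm SO}(p,q)$ when $q>3p$.
\end{subsec}

\noindent
\emph{Earlier work.}
Strongly dense free subgroups of the full group $G(K)$ were constructed in \cite{BGGT}
for algebraically closed fields of large transcendence degree,
and by Breuillard, Guralnick and Larsen \cite{BGL} for transcendental fields of characteristic 0.
Long, Reid and Wolff \cite{LRW} proved that generic Hitchin representations are strongly dense,
and Lee \cite{Lee} found strongly dense $3$-manifold groups in ${\rm SL}_4(\R)$.
These results concern sufficiently general members of a family, whereas our $\Gamma$ is prescribed.
Our free groups are Schottky groups, as in Tits \cite{Tits} and Benoist \cite{Benoist}.
The device of finding, in any non-abelian subgroup, three words with different extreme letters
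appears in \cite{BGGT2}, Appendix C,
where the analogous question is answered for the special affine group of the plane.

\begin{notation*}
We write $\HH$ for the quaternions.
Dimensions of Lie algebras and of semialgebraic sets are real dimensions.
For restricted roots and the classification of simple real Lie algebras
we refer to Helgason \cite{Helgason}, in particular to Table VI of Chapter X.
\end{notation*}

\section{Flags and loxodromic elements}
\label{s:flags}

\begin{subsec}\label{ss:notation}
Let $G$ be a semisimple $\R$-group and put $\fg=\Lie G(\R)$.
Fix a Cartan involution $\theta$ of $\fg$, with $(-1)$-eigenspace $\fs$,
and a maximal abelian subspace $\fa\subset\fs$.
We use the inner product $\langle Z,Z'\rangle=-B(Z,\theta Z')$, where $B$ is the Killing form.
Let $\Sigma$ be the restricted root system, $\fa^+$ an open Weyl chamber,
and $\Sigma^+$ the corresponding set of positive roots. Then
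\[
\fg=\theta\fu\oplus\fl\oplus\fu,\qquad \fl=\fm\oplus\fa,\qquad
\fu=\bigoplus_{\alpha\in\Sigma^+}\fg_\alpha .
\]
Here $\fl$ is the Lie algebra of the centralizer $L=M\exp\fa$ of $\fa$ in $G(\R)$.
The compact group $M$ acts on each $\fg_\alpha$ by isometries.

The points of $X$ are called \emph{flags}.
Let $x_+$ and $x_-$ be the flags with Lie algebras $\fl\oplus\fu$ and $\fl\oplus\theta\fu$.
The pairs of \emph{opposite} flags form the $G(\R)$-orbit of $(x_+,x_-)$.
This orbit is Zariski open in $X^2$ and is isomorphic to $G(\R)/L$.
The map $Z\mapsto\exp(Z)x_-$ identifies $\fu$, equivariantly for $L$, with the set of flags opposite to $x_+$.

An element of $\fg$ is \emph{regular} if it is $G(\R)$-conjugate to an element of $\fa^+$.
An element $w\in G(\R)$ is \emph{loxodromic} if
\[
w=g\,m\exp(Y)\,g^{-1}\qquad\text{with } g\in G(\R),\ m\in M,\ Y\in\fa^+ .
\]
We then put $w^\pm=gx_\pm$ and $Y_w=\Ad(g)Y$.
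The element $\exp Y_w$ is the hyperbolic part of $w$,
so $Y_w$ lies in the Lie algebra of every algebraic $\R$-subgroup containing $w$.
We have $(w^{-1})^+=w^-$.
The flags opposite to $w^-$ form a chart with origin $w^+$,
on which $w$ acts as a linear map with eigenvalues of absolute values
$e^{-\alpha(Y)}<1$, $\alpha\in\Sigma^+$.
\end{subsec}

\begin{lemma}[well known]\label{l:attracting}
Suppose that $w\in G(\R)$ fixes $x\in X$, and that its differential at $x$ has spectral radius less than $1$.
Then $w$ is loxodromic and $w^+=x$.
\end{lemma}

\begin{proof}
We may take $x=x_+$, so that $w=m\exp(Y)u$ with $m\in M$, $Y\in\fa$ and $u\in\exp\fu$.
The eigenvalues of the differential have absolute values $e^{-\alpha(Y)}$, $\alpha\in\Sigma^+$.
Hence $Y\in\fa^+$.
As $m\exp Y$ has no eigenvalue $1$ on $\fu$, the element $w$ is conjugate to $m\exp Y$ under $\exp\fu$.
\end{proof}

\begin{proposition}[Benoist and Labourie \cite{BL}; see also \cite{BQ}, Chapter 6]\label{p:lox}
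The loxodromic elements of a dense subgroup of $G(\R)$ form a Zariski dense subset of $G$.
\end{proposition}

\section{Reductions}
\label{s:reductions}

Here we assume Theorem \ref{t:triples} and prove the other two theorems.

\begin{lemma}[cf.~\cite{BGGT2}, Appendix C]\label{l:letters}
Let $\Phi$ be a free group with a fixed basis, let $\Lambda\subset\Phi$ be a non-abelian subgroup,
and let $w\in\Lambda$, $w\neq1$.
Then there are $v\in\Phi$ and $h_1,h_2,h_3\in\Lambda$ such that the reduced words of the elements
$(vh_j)w(vh_j)^{-1}$ begin with three different letters.
\end{lemma}

\begin{proof}
A nontrivial element of $\Phi$ has an attracting end in the Cayley tree.
This end is an infinite reduced word with the same first letter as the element.
Let $e$ be the attracting end of $w$.
Its stabilizer is cyclic, so the orbit $\Lambda e$ is infinite.
Choose three distinct ends $h_je$, and let $v$ move the centre of the tripod spanned by them to the identity.
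The ends $vh_je$ then begin with different letters.
\end{proof}

\begin{subsec}
\emph{Proof of Theorem \ref{t:real}.}
Let $\fg_i$ ($i\in I$) be the ideals of $\fg$ isomorphic to $\fsl_2(\R)$; there may be none.
For a loxodromic element $g$, let $\ell_i(g)=\ell_i(g^{-1})$
be the logarithm of the spectral radius of $\Ad g$ on $\fg_i$.
The trace of $\Ad g^2$ on $\fg_i$ is $1+2\cosh 2\ell_i(g)$.
Hence Proposition \ref{p:lox} provides a loxodromic $a\in\Gamma$
for which the numbers $\ell_i(a)$, $i\in I$, are pairwise distinct.

Since $D$ is $G(\R)$-stable and $(a^+,a^-)$ lies in the open orbit,
the flags $x$ with $(a^+,a^-,x)\in D$ form a proper Zariski closed subset of $X$.
We can therefore choose $g\in\Gamma$ such that the flags $ga^\pm$ and $g^{-1}a^\pm$
avoid this subset and are opposite to both $a^+$ and $a^-$.
Put $b=gag^{-1}$ and $S=\{a,a^{-1},b,b^{-1}\}$.
The four flags $s^+$, $s\in S$, are pairwise opposite, and no three of them form a triple in $D$.

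Fix a Riemannian metric on $X$.
Choose closed convex balls $B_s$ centred at the points $s^+$, so small that points of different balls are opposite and
\begin{equation}\label{e:balls}
(B_s\times B_{s'}\times B_{s''})\cap D=\varnothing\qquad\text{for distinct } s,s',s''\in S.
\end{equation}
For $i\in I$, the manifold $X$ has the flag manifold of $\fg_i$, a circle, as a direct factor.
Let $d_i(h,x)$ be the absolute value of the derivative of $h\in G(\R)$ on this circle at the image of $x$.

If $t\neq s^{-1}$, then $B_t$ is a compact subset of the chart on which $s$ acts linearly.
In particular, $d_i(s^n,x)e^{n\ell_i(a)}$ stays between two positive constants for $x\in B_t$ and $n\geq 1$.
So for large $n$ the elements $g_s=s^n$ have the following properties whenever $t\ne s^{-1}$:
\begin{enumerate}
\item[(i)] $g_s$ maps $B_t$ into the interior of $B_s$, with differential of norm less than $1/2$;
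\item[(ii)] if $\ell_i(a)>\ell_j(a)$, then $d_i(g_s,x)<d_j(g_s,x)$ for all $x\in B_t$.
\end{enumerate}
These are open conditions on the pair $(g_a,g_b)$, with the convention $g_{s^{-1}}=g_s^{-1}$.
We shall show that every pair satisfying them freely generates a strongly dense group $\Phi$.

Let $w=g_{s_1}\cdots g_{s_l}$ be a nonempty cyclically reduced word.
By (i), it maps $B_{s_1}$ into its interior as a strict contraction.
By Lemma \ref{l:attracting}, it is loxodromic and $w^+\in B_{s_1}$.
In particular $w\neq1$, so $\Phi$ is free on $g_a,g_b$.
Since $d_i(w,w^+)=e^{-\ell_i(w)}$, the chain rule and (ii) show that the numbers $\ell_i(w)$ are pairwise distinct.
An arbitrary nontrivial reduced word has the form $vwv^{-1}$, without cancellation and with $w$ cyclically reduced,
and its attracting flag is $vw^+$.
Using (i) again, we conclude that every $w\in\Phi\smallsetminus\{1\}$ is loxodromic,
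that the numbers $\ell_i(w)$ are pairwise distinct,
and that $w^+$ lies in the ball indexed by the first letter of $w$.

Let $\Lambda\subset\Phi$ be a non-abelian subgroup,
and let $H$ be the identity component of its Zariski closure.
Passing to a subgroup of finite index, which is again non-abelian, we may assume that $\Lambda\subset H(\R)$.
Take $w\in\Lambda$, $w\neq1$, and take $v,h_1,h_2,h_3$ as in Lemma \ref{l:letters}.
The flags $vh_jw^+$ lie in three different balls.
By \eqref{e:balls} and the invariance of $D$,
\[
(h_1w^+,h_2w^+,h_3w^+)\notin D .
\]
The same argument for $w^{-1}$ gives a triple outside $D$ in $\Lambda w^-$.
Since the $\ell_i(w)$ are pairwise distinct, Theorem \ref{t:triples} gives $H=G$.
\qed
\end{subsec}

\begin{subsec}
\emph{Proof of Theorem \ref{t:field}.}
Free generators can be lifted through an isogeny, so we may assume that $G=G_1\times\dots\times G_t$.
We regard each $G_i$ as defined over $\Q$.
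If $i$ satisfies (a), choose $\gamma_i\in\Gamma$ such that the trace $\tau_i$ of $\Ad\rho_i(\gamma_i)$
is not a totally real algebraic number.
By \cite{Tits}, Theorem 3, the group $\Gamma$ has a finitely generated dense subgroup.
We replace $\Gamma$ by such a subgroup containing the $\gamma_i$, keeping the original $k_i$ and $\mathcal G_i$.

Let $K_0\subset K$ be a countable algebraically closed subfield such that $\Gamma\subset G(K_0)$
and such that, for $i$ satisfying (b), the identification of $\mathcal G_i$ with $G_i$ is defined over $K_0$.
For each $i$ choose an embedding $\sigma_i\colon K_0\hookrightarrow\C$.
In case (a) we require that $\sigma_i(\tau_i)\notin\R$.
Otherwise we require that $\sigma_i$ extend the real embedding of $k_i$ given by (b).

Let $\fr_{ij}$ be the Lie algebra of the \emph{real} Zariski closure of $\sigma_i\rho_j(\Gamma)$ in $G_j(\C)$.
It is nonzero.
The complex subspaces $\fr_{ij}+\sqrt{-1}\,\fr_{ij}$ and $\fr_{ij}\cap\sqrt{-1}\,\fr_{ij}$
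are stable under a dense subgroup, and so they are ideals.
Hence $\fr_{ij}$ is either $\Lie G_j(\C)$ or a real form of it.
In the first case it is admissible, because $G_j$ is not of type $A_1$.
In the second case all adjoint traces of $\sigma_i\rho_j(\Gamma)$ are real.
By the choice of $\sigma_i$, it follows that $\fr_{ii}$ is admissible for every $i$.

Let $J$ be the set of pairs $(i,j)$ for which $\fr_{ij}$ is admissible, and consider the embedding
\[
(\sigma_i\rho_j)_{(i,j)\in J}\colon\ \Gamma\longrightarrow\prod_{(i,j)\in J}G_j(\C).
\]
After replacing $\Gamma$ by a subgroup of finite index, the real Zariski closure $R$ of the image is connected.
Its Lie algebra is a subalgebra of $\bigoplus_J\fr_{ij}$ that projects onto each summand.
It is therefore semisimple, with admissible simple ideals.
By Theorem \ref{t:real}, there is a free subgroup $\Phi\subset\Gamma$ that is strongly dense in $R$.

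Let $\Lambda\subset\Phi$ be non-abelian.
The real Zariski closure of $\sigma_i\rho_i(\Lambda)$ has Lie algebra $\fr_{ii}$,
so $\rho_i(\Lambda)$ is dense in $G_i$.
Suppose that $\Lambda$ is not dense in $G$.
By Goursat's lemma, there are $i\ne j$ and a $K_0$-isomorphism $\varphi\colon G_i\to G_j$
such that $\rho_j=\varphi\rho_i$ on $\Lambda$.
Then $\fr_{ij}$ contains the image of $\fr_{ii}$ under the differential of $\sigma_i(\varphi)$.
So it equals either this image or $\Lie G_j(\C)$, and in both cases $(i,j)\in J$.
The relation $\sigma_i\rho_j=\sigma_i(\varphi)\circ\sigma_i\rho_i$ is thus a real algebraic condition on $R$.
It holds on $\Lambda$, hence on $R$, hence on $\Gamma$.
This contradicts the density of $\Gamma$ in $G$.
\qed
\end{subsec}

\section{Subgroups of a parabolic subgroup}
\label{s:parabolic}

Call a subset of $X^3$ \emph{thin} if it is semialgebraic of dimension less than $3\dim X$.

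\begin{proposition}\label{p:parabolic}
There is a thin $G(\R)$-stable set $D_0\subset X^3$ such that,
for every proper parabolic $\R$-subgroup $Q\subset G$ and every loxodromic $w\in Q(\R)$,
at least one of the sets $(Q(\R)w^+)^3$ and $(Q(\R)w^-)^3$ is contained in $D_0$.
\end{proposition}

\begin{proof}
There are finitely many conjugacy classes of parabolic $\R$-subgroups, so we may fix one class $V$.
It is a manifold of dimension $d>0$.
For $x\in X$ and $Q\in V$, with Lie algebras $\fp_x$ and $\fq$, put
\[
c(x,Q)=\dim\fg/(\fp_x+\fq).
\]
This is the codimension of the orbit $Q(\R)x$ in $X$.
Let $D_V$ be the set of triples $(x_1,x_2,x_3)$ for which some $Q\in V$ satisfies $c(x_j,Q)\ge d/2$ for $j=1,2,3$.
By the Bruhat decomposition, $Q(\R)$ has finitely many orbits in $X$. Therefore
\[
\dim D_V\le d+3(\dim X-d/2)<3\dim X .
\]

Let $Q\in V$, and let $w\in Q(\R)$ be loxodromic.
After conjugation, $Y_w\in\fa^+$ and $w^\pm=x_\pm$.
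The element $Y_w\in\fq$ is tangent to a maximal split torus of $Q$, which is also a maximal split torus of $G$.
Since $Y_w$ is regular, this torus has Lie algebra $\fa$.
It follows that $\fl\subset\fq$, so $\ad Y_w$ has no zero eigenvalue on $\fg/\fq$.
Now $c(x_+,Q)$ counts its negative eigenvalues on $\fg/\fq$, and $c(x_-,Q)$ counts the positive ones.
These two numbers add up to $d$, so one of them is at least $d/2$.
All triples in the corresponding $Q(\R)$-orbit belong to $D_V$.
\end{proof}

\section{Semisimple subalgebras with a regular element}
\label{s:standard}

\begin{subsec}\label{ss:standard}
A semisimple subalgebra $\fh\subset\fg$ will be called \emph{standard} if it is $\theta$-stable and meets $\fa^+$.
For such $\fh$ we write $\fu_\fh=\fh\cap\fu$, and we define $\fa_\fh$, $\fm_\fh$ and $\fl_\fh$ in the same way.
Decomposing $\fh$ under $\theta$ and under an element of $\fh\cap\fa^+$, we get
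\begin{equation}\label{e:decomp}
\fh=\theta\fu_\fh\oplus\fm_\fh\oplus\fa_\fh\oplus\fu_\fh .
\end{equation}
The centralizer in $\fs$ of an element of $\fa^+$ is $\fa$.
So $\fa_\fh$ is maximal abelian in $\fh\cap\fs$,
and \eqref{e:decomp} is the decomposition of \ref{ss:notation} for $\fh$.

We say that $\fh$ is \emph{wide} if $\Ad(L)\fu_\fh$ has nonempty interior in $\fu$. Put
\[
D_\fh=G(\R)\cdot\{(x_+,\,x_-,\,\exp(Z)x_-)\mid Z\in\fu_\fh\}\ \subset X^3 .
\]
This semialgebraic set fibres over the set $G(\R)/L$ of opposite pairs, with fibre $\Ad(L)\fu_\fh$.
Hence $D_\fh$ is thin unless $\fh$ is wide.
\end{subsec}

\begin{lemma}\label{l:finite}
There is a finite set $\mathcal H$ of standard subalgebras with the following property.
If $\fh$ is the Lie algebra of a semisimple $\R$-subgroup of $G$, and $Y\in\fh$ is regular in $\fg$,
then some $g\in G(\R)$ satisfies $\Ad(g)\fh\in\mathcal H$ and $\Ad(g)Y\in\fa^+$.
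\end{lemma}

\begin{proof}
By \cite{BDR}, Corollary 0.2, the semisimple $\R$-subgroups of $G$ fall into finitely many $G(\R)$-conjugacy classes.
By Mostow \cite{Mostow}, Theorem 6, each class has a member with $\theta$-stable Lie algebra $\fh'$.
Conjugating by the maximal compact subgroup attached to $\theta$,
we arrange that $\fh'\cap\fa$ is maximal abelian in $\fh'\cap\fs$.
Fix one such $\fh'$ for each class, and fix representatives of the Weyl group of $\Sigma$ in that compact subgroup.
Let $\mathcal H$ consist of those conjugates of the algebras $\fh'$ by these representatives that meet $\fa^+$.

Given $(\fh,Y)$, first conjugate $\fh$ to some $\fh'$.
As $\ad Y$ is diagonalizable over $\R$, an inner automorphism of $\fh'$ moves $Y$ into $\fh'\cap\fa$.
An element of the Weyl group then moves it into $\fa^+$.
\end{proof}

\begin{lemma}\label{l:orbit}
Let $H\subset G$ be a connected reductive $\R$-subgroup whose centre contains no nontrivial split torus.
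Assume that the derived algebra $\fh$ of $\Lie H(\R)$ is standard.
Then every triple of pairwise opposite flags in $H(\R)x_+$ belongs to $D_\fh$.
\end{lemma}

\begin{proof}
Translating by $H(\R)$, we may assume that the first flag is $x_+$.
Take $Y\in\fh\cap\fa^+$.
The stabilizer of $x_+$ in $H$ is the minimal parabolic $\R$-subgroup of $H$ defined by $Y$.
By the Bruhat decomposition of $H(\R)$, any point of the orbit can be written as $unx_+$,
where $u\in\exp\fu_\fh$ and where $n\in H(\R)$ normalizes $\fa_\fh$.
The flag $nx_+$ corresponds to the Weyl chamber of $\fa$ containing $\Ad(n)Y$.
If $unx_+$ is opposite to $x_+$, then so is $nx_+$, and hence $nx_+=x_-$.
Our triple is thus $(x_+,ux_-,u'x_-)$ with $u,u'\in\exp\fu_\fh$.
It remains to translate it by $u^{-1}$.
\end{proof}

\section{Wide subalgebras}
\label{s:wide}

Let $\fh\subset\fg$ be a wide standard subalgebra.
The stabilizer of $\fu_\fh$ in $L$ has dimension at least $\dim\fl_\fh$, and so
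\begin{equation}\label{e:ineq}
\dim\fu-\dim\fu_\fh\ \le\ \dim\fl-\dim\fl_\fh .
\end{equation}
Write $Z_\alpha$ for the component of $Z\in\fu$ in $\fg_\alpha$.
Since $L$ preserves the root spaces,
\begin{equation}\label{e:nonzero}
\text{for each $\alpha\in\Sigma^+$ there is $Z\in\fu_\fh$ with $Z_\alpha\ne0$.}
\end{equation}

\begin{lemma}\label{l:rank}
If $\fg$ is simple and admissible, then $\fa\subset\fh$.
\end{lemma}

\begin{proof}
Let $\fb$ be the orthogonal complement of $\fa_\fh$ in $\fa$.
By \eqref{e:decomp}, we have $B(\fb,\fh)=0$.
Divide $\Sigma^+$ into classes by declaring two roots equivalent when they agree on $\fa_\fh$.
For a class $C$, let $S_C\subset\fb^*$ be the span of the restrictions $\alpha|_\fb$, $\alpha\in C$.
The spaces $S_C$ together span $\fb^*$.We first show that their sum is direct.

If $Z\in\fu_\fh$, then $Z_C=\sum_{\alpha\in C}Z_\alpha$ is a weight component of $Z$ for $\fa_\fh$, so it lies in $\fh$.
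Hence, for $T\in\fb$,
\[
\sum_{\alpha\in C}\alpha(T)\,|Z_\alpha|^2=\langle[T,Z_C],Z_C\rangle=-B(T,[Z_C,\theta Z_C])=0 .
\]
Thus the map $\nu(Z)=(|Z_\alpha|^2)_{\alpha\in\Sigma^+}$ sends $\fu_\fh$ into the linear subspace
\[
E=\Big\{(t_\alpha)\in\R^{\Sigma^+}\ \Big|\ \sum_{\alpha\in C}t_\alpha\,\alpha|_\fb=0\ \text{ for every class } C\Big\},
\]
whose codimension is $\sum_C\dim S_C$.
We have $L=M\exp(\fb)\exp(\fa_\fh)$, where $M$ preserves $\nu$ and $\exp(\fa_\fh)$ preserves $\fu_\fh$.
So $\nu(\Ad(L)\fu_\fh)$ is contained in the image of
\[
\fb\times E\longrightarrow\R^{\Sigma^+},\qquad (T,(t_\alpha))\longmapsto(e^{2\alpha(T)}t_\alpha).
\]
Since $\fh$ is wide, this image has nonempty interior.
Therefore $\sum_C\dim S_C\le\dim\fb$, and $\fb^*=\bigoplus_C S_C$.

Suppose that $\fb\ne0$; then $\dim\fa\geq2$.
Choose a root $\alpha$ with $\alpha|_\fb\ne0$.
For any root $\gamma$, let $C(\gamma)$ be the class of the positive one among $\pm\gamma$.
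If $\gamma$ is not proportional to $\alpha$ and $\langle\alpha,\gamma\rangle<0$, then $\alpha+\gamma$ is a root, and
\[
0\ne\alpha|_\fb\in S_{C(\alpha)}\cap\big(S_{C(\gamma)}+S_{C(\alpha+\gamma)}\big).
\]
By directness, $C(\alpha)$ equals $C(\gamma)$ or $C(\alpha+\gamma)$.
In either case $\gamma$ is a multiple of $\alpha$ on $\fa_\fh$.
So this holds for all roots that are not orthogonal to $\alpha$.
These roots span $\fa^*$, because their span is stable under the Weyl group and $\Sigma$ is irreducible.
It follows that $\dim\fa_\fh=1$.

We can thus choose $Y\in\fh\cap\fa^+$ such that the positive eigenvalues of $\ad Y$ on $\fh$ belong to $\{1,2\}$.
By \eqref{e:nonzero}, we have $\alpha(Y)\in\{1,2\}$ for all $\alpha\in\Sigma^+$.
The highest root then has height at most $2$.
So $\Sigma$ has type $A_2$, and both eigenvalues occur on $\fh$.
As $\fg$ is admissible, it is $\fsl_3(\R)$ or $\fsl_3(\C)$, and $\fm$ is abelian.
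The noncompact simple ideal of $\fh$ is therefore quasi-split with restricted root system $BC_1$,
which means that it is $\fsu(1,2)$.
In particular $\fm\neq0$, so $\fg=\fsl_3(\C)$.
Now \eqref{e:ineq} gives $6-3\le4-2$, a contradiction.
\end{proof}

For a noncompact simple real Lie algebra we put
\[
r=\dim\fa,\qquad \delta(\fg)=\dim\fu-\dim\fm .
\]
Table \ref{tab} lists all such algebras with restricted root system
$A_r$ or $B_r$ ($r\ge3$), $C_r$ or $BC_r$ ($r\ge2$), or $F_4$.
The multiplicities are those of \cite{Helgason}, in order of increasing root length.
The last column follows from them, since $\delta(\fg)=3\dim\fu+r-\dim\fg$.

\begin{table}[ht]
\[
\begin{array}{c|l|l|l}
\Sigma&\fg&\text{multiplicities}&\delta(\fg)\\ \hline
A_r&\fsl_{r+1}(\R)&1&r(r+1)/2\\
&\fsl_{r+1}(\C)&2&r^2\\
&\fsl_{r+1}(\HH)&4&2r^2-r-3\\ \hline
B_r&\fso(r,r+d),\ d\ge1&d,\,1&r^2-r+rd-d(d-1)/2\\
&\fso_{2r+1}(\C)&2,\,2&2r^2-r\\ \hline
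C_r&\fsp_{2r}(\R)&1,\,1&r^2\\
&\fsu(r,r)&2,\,1&2r^2-2r+1\\
&\fso^*(4r)&4,\,1&4r^2-6r\\
&\fsp_{2r}(\C)&2,\,2&2r^2-r\\
&\fsp(r,r)&4,\,3&4r^2-4r\\
&\fso(2,2+d),\ d\geq 1\ \ (r=2)&d,\,1&2+2d-d(d-1)/2\le5\\
&\fe_{7(-25)}\ \ (r=3)&8,\,1&23\\ \hline
BC_r&\fsu(r,r+d),\ d\ge1&2d,\,2,\,1&2r^2-2r+1+d(2r-d)\\
&\fso^*(4r+2)&4,\,4,\,1&4r^2-2r-1\\
&\fsp(r,r+d),\ d\ge1&4d,\,4,\,3&4r^2-4r+d(4r-2d-1)\\
&\fe_{6(-14)}\ \ (r=2)&8,\,6,\,1&14\\ \hline
F_4&\ff_{4(4)}&1,\,1&24\\
&\fe_{6(2)}&2,\,1&34\\
&\fe_{7(-5)}&4,\,1&51\\
&\fe_{8(-24)}&8,\,1&80\\
&\ff_4(\C)&2,\,2&44
\end{array}
\]
\caption{The invariant $\delta$.}\label{tab}
\end{table}

\begin{proposition}\label{p:simple}
If $\fg$ is simple and admissible, then $\fh=\fg$.
\end{proposition}

\begin{proof}
By Lemma \ref{l:rank} and \eqref{e:nonzero}, the algebra $\fh$ contains $\fa$ and has restricted root system $\Sigma$.
Removing its compact ideals does not change $\fu_\fh$, so we may assume that $\fh$ is simple.
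Suppose that $\fh\ne\fg$.
Since $\fu$ and $\theta\fu$ generate $\fg$, we have $\fu_\fh\neq\fu$.
Thus the multiplicities of $\fh$ are at most those of $\fg$, and at least one is smaller.
Inequality \eqref{e:ineq} becomes
\begin{equation}\label{e:delta}
\delta(\fh)\ge\delta(\fg).
\end{equation}

First let $\fg$ be quasi-split, which includes the complex case.
Then $\dim\fm\le r$, with equality only when $\fg$ is complex or $\fg\simeq\fsu(r,r+1)$.
Multiplicities are constant on each Weyl orbit of roots, and each orbit contains at least $r$ positive roots. Hence
\[
r\le\dim\fu-\dim\fu_\fh\le\dim\fm-\dim\fm_\fh\le r .
\]
It follows that $\dim\fm=r$ and $\fm_\fh=0$.
So $\fh$ is split, $\Sigma$ is reduced, and $\fg$ is complex.
Then $|\Sigma^+|=\dim\fu-\dim\fu_\fh=r$.
This gives $\fg\simeq\fsl_2(\C)$, which is not admissible.

In view of the isomorphisms
\[
\fsp(1,1)\simeq\fso(1,4),\quad \fsl_2(\HH)\simeq\fso(1,5),\quad
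\fso^*(6)\simeq\fsu(1,3),\quad \fso^*(8)\simeq\fso(2,6),
\]
the following cases cover all admissible algebras that are not quasi-split.
In each case Table \ref{tab} contradicts \eqref{e:delta}.

\smallskip
(1) $\fg=\fsl_{r+1}(\HH)$, $r\ge3$.
Then $\delta(\fh)\le r^2<2r^2-r-3$.

(2) $\fg=\fso(r,r+d)$, $3\le d\le r$.
The long roots have multiplicity $1$, so $\fh\simeq\fso(r,r+d')$ with $d'<d$.
Passing from $e-1$ to $e$ in this family increases $\delta$ by $r-e+1$, which is positive for $e\le r$.

(3) $\fg=\fso^*(4r)$, $r\ge3$, or $\fg=\fe_{7(-25)}$.
The long roots have multiplicity $1$.
For $r\geq 3$ we have $r^2<2r^2-2r+1<4r^2-6r$, and for $r=3$ the last number is $18<23$.

(4) $\fg=\fsp(r,r)$, $r\ge2$.
For $r\geq 2$, every other entry of type $C_r$ is less than $4r^2-4r$.

(5) $\fg=\fsu(r,r+d)$, $2\le d\le r$.
The roots of middle length have multiplicity $2$, so $\fh\simeq\fsu(r,r+d')$ with $d'<d$.
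The function $d(2r-d)$ is strictly increasing for $d\le r$.

(6) $\fg=\fso^*(4r+2)$, $r\ge2$, or $\fg=\fe_{6(-14)}$.
The long roots have multiplicity $1$.
For all $d$ we have
\[
\delta(\fsu(r,r+d))\le3r^2-2r+1<4r^2-2r-1,
\]
and for $r=2$ the last number is $11<14$.

(7) $\fg=\fsp(r,r+d)$, $r\ge2$, $1\le d\le r$.
Passing from $e-1$ to $e$ in this family increases $\delta$ by $4(r-e)+1$, which is positive for $e\le r$.
So $\fh$ is not in this family, and $\delta(\fg)\ge4r^2-3>4r^2-2r-1$.
By (6), this also excludes $\fsu(r,r+d')$ and $\fso^*(4r+2)$.
The multiplicity $6$ excludes $\fe_{6(-14)}$.

(8) $\fg=\fe_{7(-5)}$ or $\fg=\fe_{8(-24)}$.
The long roots have multiplicity $1$, and $24<34<51<80$.
\end{proof}

\begin{corollary}\label{c:wide}
Assume that all simple ideals $\fg_i$ of $\fg$ are admissible,
and let $\fh\ne\fg$ be a wide standard subalgebra.
Then there are $i\ne j$ such that $\fg_i\simeq\fg_j\simeq\fsl_2(\R)$
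and the image of $\fh$ in $\fg_i\oplus\fg_j$ is the graph of an isomorphism.
\end{corollary}

\begin{proof}
The projection of $\fh$ to any ideal of $\fg$ is standard and wide.
By Proposition \ref{p:simple}, the algebra $\fh$ projects onto each $\fg_i$.
By Goursat's lemma, its image in some $\fg_i\oplus\fg_j$ is the graph of an isomorphism.
Inequality \eqref{e:ineq} for this graph reads $\dim(\fu\cap\fg_j)\le\dim(\fl\cap\fg_j)$.
In other words, $\delta(\fg_j)$ is at most the real rank $r$ of $\fg_j$.

Every admissible algebra in Table \ref{tab} has $\delta>r$.
Any other admissible algebra is split, complex, or isomorphic to $\fsu(1,2)$.
In these cases $\delta$ equals $|\Sigma^+|$, $2|\Sigma^+|-r$ and $2$, respectively.
So $\delta\le r$ forces $\fg_j\simeq\fsl_2(\R)$.
\end{proof}

\section{Triples of flags in general position}
\label{s:proof}

\begin{subsec}
\emph{Proof of Theorem \ref{t:triples}.}
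Consider the union of the following thin $G(\R)$-stable sets:
\begin{itemize}
\item the set of triples that are not pairwise opposite;
\item the set $D_0$ of Proposition \ref{p:parabolic};
\item the sets $D_\fh$, for those $\fh$ in the finite set $\mathcal H$ of Lemma \ref{l:finite} that are not wide.
\end{itemize}
Add its images under permutations of the factors, and let $D$ be the Zariski closure of the result.
A semialgebraic set has the same dimension as its Zariski closure, so $D\ne X^3$.

Let $H$ and $w$ be as in the theorem.
By Proposition \ref{p:parabolic}, no proper parabolic $\R$-subgroup of $G$ contains $H$.
The normalizer of a nontrivial unipotent $\R$-subgroup lies in such a parabolic subgroup
(Borel and Tits \cite{BT}, Proposition 3.1), and so does the centralizer of a nontrivial split torus.
Hence $H$ is reductive, and its centre contains no nontrivial split torus.
The element $Y_w$ is tangent to a split torus of $H$, so it belongs to the derived algebra $\fh$ of $\Lie H(\R)$.

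By Lemma \ref{l:finite}, after conjugation we have $\fh\in\mathcal H$ and $Y_w\in\fa^+$, so that $w^+=x_+$.
By hypothesis, the orbit $H(\R)x_+$ contains a triple outside $D$.
Its flags are pairwise opposite, so it belongs to $D_\fh$ by Lemma \ref{l:orbit}.
Thus $D_\fh\not\subset D$, and $\fh$ is wide.

If $\fh=\fg$, then $H=G$.
Otherwise, by Corollary \ref{c:wide}, the algebra $\fh$ projects onto the graph of an isomorphism
$\varphi\colon\fg_i\to\fg_j$ between two distinct ideals isomorphic to $\fsl_2(\R)$.
Since $w$ normalizes $\fh$, the map $\varphi$ commutes with $\Ad w$.
So $\Ad w$ has the same eigenvalues on $\fg_i$ and on $\fg_j$.
This proves Theorem \ref{t:triples}, and Theorems \ref{t:real} and \ref{t:field} follow by Section \ref{s:reductions}.
\qed
\end{subsec}

We finish by showing that, for some of the excluded groups, no open condition can ensure strong density.

\begin{proposition}\label{p:fail}
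Let $G={\rm SO}(p,q)$ with $p\ge1$ and $q>3p$.
The set of pairs that freely generate a strongly dense subgroup has empty interior in $G(\R)\times G(\R)$.
\end{proposition}

\begin{proof}
Suppose that this set contains a nonempty open set $O$.
By Proposition \ref{p:lox}, some nontrivial word $w$ takes a loxodromic value at a point of $O$.
Being loxodromic is an open condition, so after shrinking $O$ we may assume that all values of $w$ on $O$ are loxodromic.
The word map $w\colon G\times G\to G$ is dominant (Borel \cite{Borel}, Theorem B), so $w(O)$ has nonempty interior.
The elements of finite order are dense in the compact Lie group $M$, for the usual topology.
Hence there is $(a,b)\in O$ for which some positive power $h$ of $w(a,b)$ is conjugate to an element of $\exp\fa$.

The element $h$ is the identity on a subspace of codimension $2p$ in $\R^{p+q}$.
Choose a conjugate $h'$ of $h$ in the free group $\langle a,b\rangle$ that does not commute with $h$.
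Since $p+q>4p$, the elements $h$ and $h'$ fix a common nonzero vector.
So the non-abelian group $\langle h,h'\rangle$ is not dense, a contradiction.
\end{proof}

\begin{thebibliography}{BGGT15}

\bibitem[Be97]{Benoist}
Y.~Benoist,
\textit{Propri\'et\'es asymptotiques des groupes lin\'eaires},
Geom. Funct. Anal. \textbf{7} (1997), 1--47.

\bibitem[BL93]{BL}
Y.~Benoist and F.~Labourie,
\textit{Sur les diff\'eomorphismes d'Anosov affines \`a feuilletages stable et instable diff\'erentiables},
Invent. Math. \textbf{111} (1993), 285--308.

\bibitem[BQ16]{BQ}
Y.~Benoist and J.-F.~Quint,
\emph{Random Walks on Reductive Groups},
Ergeb. Math. Grenzgeb. (3) 62, Springer, Cham, 2016.

\bibitem[Bo83]{Borel}
A.~Borel,
\textit{On free subgroups of semi-simple groups},
Enseign. Math. (2) \textbf{29} (1983), 151--164.

\bibitem[BT71]{BT}
A.~Borel and J.~Tits,
\textit{\'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs, I},
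Invent. Math. \textbf{12} (1971), 95--104.

\bibitem[BDR18]{BDR}
M.~Borovoi, C.~Daw, and J.~Ren,
\textit{Conjugation of semisimple subgroups over real number fields of bounded degree},
\url{arXiv:1802.05894}.

\bibitem[BGGT12]{BGGT}
E.~Breuillard, B.~Green, R.~Guralnick, and T.~Tao,
\textit{Strongly dense free subgroups of semisimple algebraic groups},
Israel J. Math. \textbf{192} (2012), 347--379.

\bibitem[BGGT15]{BGGT2}
E.~Breuillard, B.~Green, R.~Guralnick, and T.~Tao,
\textit{Expansion in finite simple groups of Lie type},
J. Eur. Math. Soc. \textbf{17} (2015), 1367--1434.

\bibitem[BGL22]{BGL}
E.~Breuillard, R.~Guralnick, and M.~Larsen,
\textit{Strongly dense free subgroups of semisimple algebraic groups II},
\url{arXiv:2212.08114}.

\bibitem[He78]{Helgason}
S.~Helgason,
\emph{Differential Geometry, Lie Groups, and Symmetric Spaces},
Academic Press, New York, 1978.

\bibitem[Le24]{Lee}
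R.~Lee,
\textit{Strongly dense representations of hyperbolic 3-manifold groups},
\url{arXiv:2401.08007}.

\bibitem[LRW22]{LRW}
D.~D.~Long, A.~W.~Reid, and M.~Wolff,
\textit{Most Hitchin representations are strongly dense},
preprint, 2022.

\bibitem[Mo55]{Mostow}
G.~D.~Mostow,
\textit{Some new decomposition theorems for semi-simple groups},
Mem. Amer. Math. Soc. \textbf{14} (1955), 31--54.

\bibitem[Ri67]{Richardson}
R.~W.~Richardson, Jr.,
\textit{A rigidity theorem for subalgebras of Lie and associative algebras},
Illinois J. Math. \textbf{11} (1967), 92--110.

\bibitem[Ti72]{Tits}
J.~Tits,
\textit{Free subgroups in linear groups},
J. Algebra \textbf{20} (1972), 250--270.

\bibitem[Vi71]{Vinberg}
\`E.~B.~Vinberg,
\textit{Rings of definition of dense subgroups of semisimple linear groups},
Math. USSR Izv. \textbf{5} (1971), 45--55.

\end{thebibliography}
\end{document}
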